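\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\Q}{\mathcal Q}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}
\title[Optimal decay in the Landis--Oleinik problem]{Optimal decay in the Landis--Oleinik problem\\ for coefficients that are rough in time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine how fast $u(\,\cdot\,,0)$ can decay at infinity when $|\partial_tu+\sum a^{ij}\partial_{ij}u|\le M(|u|+|\nabla u|)$ in $\Rn\times[0,T]$, $n\ge2$, in terms of the modulus of continuity of $a^{ij}$ in time. The optimal rate is Gaussian for Lipschitz coefficients, $\exp(-c|x|^2\log|x|)$ for log-Lipschitz ones, $\exp(-c|x|^{p}(\log|x|)^{1-p/2})$ with $p=4\alpha/(3\alpha-1)$ for $C^\alpha$, $\alpha>1/3$, and $\exp(-\exp(c|x|^{2/3}))$ for $C^{1/3}$. The conjecture of Landis and Oleinik holds for a modulus of continuity if and only if the modulus satisfies Osgood's condition.
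\end{abstract}
\maketitle

\section{Introduction}\label{S:1}
After reversing time, a conjecture of E.M. Landis and O.A. Oleinik \cite[\S4]{lo} reads as follows:

\medskip
{\it Let $u$ be a bounded solution in $\Rn\times[0,T]$ of a backward uniformly parabolic equation whose coefficients behave suitably at infinity. If $|u(x,0)|\le Ne^{-|x|^{2+\epsilon}}$ for some $N,\epsilon>0$, then $u\equiv0$.}
\medskip

Escauriaza, Kenig, Ponce and Vega \cite[Theorem 1]{ekpv} proved it for the backward heat operator with bounded lower order terms and solutions of Gaussian growth. They showed that a nonzero $u(\,\cdot\,,0)$ has $L^2$-norm at least $e^{-N|y|^2}$ on $B_{|y|/2}(y)$ and at least $e^{-N|y|^2\log|y|}$ on $B_1(y)$. They later found the best Gaussian for the heat operator with a bounded potential \cite{ekpv2}. Nguyen \cite{n} extended the results of \cite{ekpv} to
\[P=\partial_t+\sum_{i,j=1}^na^{ij}(x,t)\partial_{ij}\ ,\qquad A=(a^{ij})\ ,\]
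when $|\partial_tA|\le M$, $|\nabla A|\le M\langle x\rangle^{-1-\epsilon}$ and $|A(x,t)-A(x,s)|\le M\langle x\rangle^{-1}|t-s|^{1/2}$. Wu and Zhang \cite{wz} proved uniqueness, also in exterior domains, for $A$ Lipschitz in $(x,t)$ with $|x||\nabla A|$ small.

These works require Lipschitz continuity in time. Less is needed for two related properties. Space-like unique continuation holds for coefficients of class $C^{1/3}$ in time (Koch and Tataru \cite{kt}), and backward uniqueness in $L^2$ holds under Osgood's condition (Del Santo and Prizzi \cite{dp,dp2}). Here we find how the decay at infinity depends on the regularity in time.

We keep the spatial hypothesis of \cite{wz}. Thus $A$ is real and symmetric, $M\ge1$, and in $\Rn\times[0,T]$
\begin{gather}
\lambda I\le A\le\lambda^{-1}I\ ,\quad |\nabla A|\le M\ ,\quad \limsup_{|x|\to\infty}\ \sup_t\,|x||\nabla A(x,t)|<\epsilon_0\ ,\label{E:A}\\
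|A(x,t)-A(x,s)|\le M\omega(|t-s|)\ ,\label{E:om}\\
|Pu|\le M(|u|+|\nabla u|)\ .\label{E:u}
\end{gather}
Here $\epsilon_0=\epsilon_0(n,\lambda)>0$ is a small constant and $\omega$ is a \emph{modulus}: a continuous, increasing, concave function with $\omega(0)=0$. The symbols $\nabla$ and $D^2$ refer to $x$, and $B_r(y)$ is the open ball with center $y$ and radius $r$. Solutions are real and continuous, with $\partial_tu,D^2u\in L^2_{loc}$. As $\nabla A$ is bounded, $P$ may equally be taken in divergence form.

We call $\omega$ \emph{regular of index $\alpha$} if, for small $s>0$, it is $C^1$ and $s\omega'(s)/\omega(s)$ is monotone, with limit $\alpha$ at $0$. When $\alpha>1/3$ and $R$ is large, define
\begin{equation}\label{E:rate}
\Omega(R)=R^2\,\frac{\omega(\delta)}{\delta}\ ,\quad\text{where $\delta=\delta(R)$ is the small root of}\quad\frac{\omega(\delta)^3}{\delta}=\frac{\log R}{R^2}\ .
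\end{equation}
For the remaining $R$, extend $\Omega(R)/R^2$ continuously as a constant.

\begin{theorem}\label{T:1}
Let $\omega$ be regular of index $\alpha>1/3$. Assume \eqref{E:A}--\eqref{E:u} and $|u(x,t)|\le Me^{M\Omega(|x|)}$ in $\Rn\times[0,T]$.
\begin{itemize}
\item If $u(\,\cdot\,,0)\not\equiv0$, there is $N>0$ such that for $|y|\ge N$ and $1\le r\le|y|/2$,
\[\|u(\,\cdot\,,0)\|_{L^2(B_r(y))}\ge e^{-N\Omega(|y|)\log(|y|/r)}\ .\]
\item If $\int_0^1ds/\omega(s)=\infty$ and $|u(x,0)|\le C_ke^{-k\Omega(|x|)}$ for every $k\ge1$, then $u\equiv0$.
\end{itemize}
\end{theorem}

For $\omega(s)=s$ we have $\Omega(R)=R^2$, and the case $A=I$ gives \cite[Theorem 1]{ekpv}. For $\omega(s)=s\log^\beta(1/s)$ we have $\Omega(R)\approx R^2\log^\beta R$, and for $\omega(s)=s^\alpha$
\[\Omega(R)=R^{\frac{4\alpha}{3\alpha-1}}(\log R)^{-\frac{1-\alpha}{3\alpha-1}}\ .\]
These rates are optimal, logarithms included, even when $A$ does not depend on $x$.

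\begin{theorem}\label{T:2}
Let $n\ge2$ and let $\omega$ be regular of index $\alpha>1/3$. There are $A=A(t)$ and $u$ satisfying \eqref{E:A}--\eqref{E:u} in $\Rn\times[0,1]$, and $C,c>0$, such that
\[u(\,\cdot\,,0)\not\equiv0\quad\text{and}\quad|u(x,t)|\le Ce^{-c\Omega(|x|)}\ .\]
\end{theorem}

So among these moduli, the Gaussian lower bound holds only in the Lipschitz case. The conjecture itself needs less, and the next result assumes no regularity of $\omega$.

\begin{theorem}\label{T:3}
Assume \eqref{E:A}--\eqref{E:u} and $|u(x,t)|\le Me^{|x|^2H(|x|)}$, where $H\ge1$ is nondecreasing and
\begin{equation}\label{E:osg}
\int_1^\infty\frac{dr}{r\left(H(r)+r\omega(1/r)\right)}=\infty\ .
\end{equation}
If $|u(x,0)|\le Ne^{-|x|^{2+\epsilon}}$ for some $N,\epsilon>0$, then $u\equiv0$ in $\Rn\times[0,T]$.
\end{theorem}

For constant $H$, \eqref{E:osg} is Osgood's condition $\int_0^1ds/\omega(s)=\infty$. When this fails, \cite[Theorem 3]{dp} provides a function $\frac12\le l(t)\le\frac32$ with modulus $C\omega$ and a smooth bounded $u$, with support $\{t\ge0\}$, which satisfies \eqref{E:u} for $P=\partial_t+\partial_1^2+l(t)\partial_2^2$. Hence, for $n\ge2$, \emph{the conjecture holds in the class \eqref{E:A}--\eqref{E:u} if and only if $\omega$ satisfies Osgood's condition.}

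At the exponent of \cite{kt}, the optimal rate becomes doubly exponential.

\begin{theorem}\label{T:4}
Let $\omega(s)=s^{1/3}$.
\begin{itemize}
\item If \eqref{E:A}--\eqref{E:u} hold, $|u|\le M\exp(e^{M|x|^{2/3}})$ and $u(\,\cdot\,,0)\not\equiv0$, there is $N$ such that $\|u(\,\cdot\,,0)\|_{L^2(B_1(y))}\ge\exp(-e^{N|y|^{2/3}})$ for $|y|\ge N$.
\item If $n\ge2$, there are $A=A(t)$ and $u$ satisfying \eqref{E:A}--\eqref{E:u} in $\Rn\times[0,1]$, with $u(\,\cdot\,,0)\not\equiv0$ and $|u|\le C\exp(-e^{c|x|^{2/3}})$ for some $C,c>0$.
\end{itemize}
\end{theorem}

We make no claim of optimality for $n=1$, or for the factor $\log(|y|/r)$ in Theorem \ref{T:1}.

The lower bounds rest on a local Carleman inequality. After a localization in frequency, the conjugated operator is a Cauchy--Riemann operator with a potential. The rough part of the potential is removed as in the similarity principle \cite{v}, and the rest is handled by H\"ormander's commutator argument \cite{h}. We use the inequality with two weights. One is a version of the Gaussian weight of \cite{ef,ekpv,kt}. The other is related to the weights in \cite{ess,wz}; the power $R^{2/3}|x|^{4/3}$ occurs in \cite{wz}. Theorem \ref{T:3} follows by an iteration modelled on the proof of T\"acklind's theorem \cite{t} for the well-posed Cauchy problem. The examples follow the idea of Pli\'s \cite{p} and Meshkov \cite{m} of cutting off each local solution where another one dominates.

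Sections \ref{S:2}--\ref{S:5} treat the four theorems in order, except that the second part of Theorem \ref{T:1} is proved at the end of section \ref{S:4}.

\section{Proof of Theorem \ref{T:1}}\label{S:2}
We need six Lemmas. In the first five, $C$ and $c$ denote positive constants depending only on $n$ and $\lambda$. The dot product on $\mathbb C^n$ is bilinear.

\begin{lemma}\label{L:cr}
Let $Z=\partial_t+p\cdot\nabla$, $p\in\mathbb C^n$. Let $W:\R^{n+1}\to\mathbb C$ be continuous, with $|\nabla W|\le\mu$ and $|W(x,t)-W(x,s)|\le\mu(|t-s|+\delta)$. Then $W=W_0+Zb$, where $b$ is locally Lipschitz and
\[|\nabla W_0|+|\partial_tW_0|+\delta^{-2}|b|\le C(1+|p|)\mu\ .\]
\end{lemma}
\begin{proof}
Write $Z=X+iY$ with $X=(\re p,1)$, $Y=(\im p,0)$. On $\R^2$ let $K(s)=\chi(s)/2\pi(s_1+is_2)$, where $\chi$ is smooth, radial, supported in the unit disc and equal to $1$ near $0$. Then $\int K=0$, and $(\partial_1+i\partial_2)K$ is the Dirac mass minus a function $K_0\in C_0^\infty$. With $z_s=z-\delta s_1X-\delta s_2Y$, set
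\[b(z)=\delta\int K(s)W(z_s)\,ds\ ,\qquad W_0(z)=\int K_0(s)W(z_s)\,ds\ .\]
Then $Zb=W-W_0$, $XW_0=\delta^{-1}\int\partial_1K_0(s)W(z_s)\,ds$ and $|\nabla W_0|+\delta^{-1}|\nabla b|\le C\mu$. The bounds for $b$ and $XW_0$, and so for $\partial_tW_0$, follow because $K$ and $\partial_1K_0$ have mean zero and $|W(z_s)-W(z)|\le C(1+|p|)\mu\delta$. As $\nabla b$ and $Zb$ are locally bounded, $b$ is locally Lipschitz.
\end{proof}

Let $\Q_r=\{|x|\le r,\ |t|\le r\}$. Given $\psi\in C^{2,1}(\Q_r)$ and a constant matrix $A_0$, define for $\xi\in\Rn$, with the derivatives of $\psi$ taken at the origin,
\begin{align*}
q(\xi)&=\psi_t+A_0\xi\cdot\xi-A_0\nabla\psi\cdot\nabla\psi\ ,\\
Q(\xi)&=\psi_{tt}-4A_0\nabla\psi\cdot\nabla\psi_t+4D^2\psi\,A_0\nabla\psi\cdot A_0\nabla\psi+4D^2\psi\,A_0\xi\cdot A_0\xi\ .
\end{align*}
For $E\ge2$, we say that $\psi$ is \emph{$E$-pseudoconvex} for $A_0$ in $\Q_r$ if its derivatives in $(x,t)$ of orders one to three are bounded by $E$, and $Q(\xi)\ge1/E$ whenever $|q(\xi)|\le1/E$. We write
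\[P_h=h\partial_t+h^2\sum a^{ij}\partial_{ij}\ ,\qquad\|v\|_*=\|v\|+\|h\nabla v\|+\|h^2D^2v\|\ ,\qquad\ell=h^{1/3}\ ,\]
where $\|\cdot\|$ is the $L^2$-norm.

\begin{lemma}\label{L:car}
There is $m_0=m_0(n,\lambda)$ with the following property. Let $\Lambda\ge1$, $\e\le E^{-m_0}$ and $0<h\le\e e^{-\Lambda}$. Assume that in $\Q_\ell$ the function $\psi$ is $E$-pseudoconvex for $A_0=A(0,0)$, and
\[|\nabla A|\le\e\ ,\qquad|A(x,t)-A(x,s)|\le\e\big(|t-s|+\sqrt{\Lambda h}\big)\ .\]
Then, for $v\in C_0^\infty(\Q_{\ell/2})$,
\[h^{1/2}\|v\|_*\le E^Ce^{\Lambda/6}\|Lv\|\ ,\qquad L=e^{\psi/h}P_he^{-\psi/h}\ .\]
\end{lemma}
\begin{proof}
The exponents $C$ below do not depend on $m_0$. Take $g_0\in C_0^\infty(B_1)$ with $\|g_0\|=1$, put $g(x)=h^{-n/3}g_0(h^{-2/3}x)$ and
\[\T v(x,t,\xi)=(2\pi h)^{-n/2}\int g(x-y)e^{-i\xi\cdot y/h}v(y,t)\,dy\ .\]
We have $\T\partial_t=\partial_t\T$ and $\T h\nabla=(i\xi+h\nabla)\T$. By Plancherel's theorem for fixed $(x,t)$, $\T$ is an isometry, and
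\[\|(h\nabla)^j\T v\|\le Ch^{j/3}\|v\|\quad(j=1,2)\ ,\qquad\|\T(fv)-f\T v\|\le h^{2/3}\|\nabla f\|_\infty\|v\|\ .\]
Hence $w=\T v$, which is supported in $\Q_{3\ell/4}\times\Rn$, satisfies
\begin{equation}\label{E:T}
\|(1+|\xi|)h\nabla w\|\le Ch^{1/3}\|v\|_*\ ,\qquad c\|v\|_*\le\|(1+|\xi|^2)w\|\le C\|v\|_*\ .
\end{equation}
With $\zeta=i\xi-\nabla\psi(x,t)$, the same rules show that $\T Lv$ equals
\[h\partial_tw+2A\zeta\cdot h\nabla w+(A\zeta\cdot\zeta-\psi_t)w\]
up to an error of norm at most $E^Ch^{2/3}\|v\|_*$. Let $\zeta_0=i\xi-\nabla\psi(0,0)$ and
\[Z=\partial_t+2A_0\zeta_0\cdot\nabla\ ,\qquad V=A_0\zeta\cdot\zeta-\psi_t\ ,\qquad W=(A-A_0)\zeta_0\cdot\zeta_0\ .\]
Since $\Lambda\le\log(1/h)$, we have $|A-A_0|+|\zeta-\zeta_0|\le CE\ell$ in $\Q_\ell$. Thus \eqref{E:T} gives
\begin{equation}\label{E:model}
\|(hZ+V+W)w\|\le\|Lv\|+E^Ch^{2/3}\|v\|_*\ .
\end{equation}

Now fix $\xi$ and take norms in $(x,t)$. If $|q(\xi)|>1/E$, then $|q(\xi)|\ge E^{-C}(1+|\xi|^2)$, while $|\re(V+W)+q(\xi)|\le E^C\ell(1+|\xi|^2)$. As $\partial_t$ is antisymmetric,
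\begin{equation}\label{E:ell}
(1+|\xi|^2)\|w\|\le E^C\|(h\partial_t+V+W)w\|\ .
\end{equation}

If $|q(\xi)|\le1/E$, then $|\xi|\le CE$. Extend $W$ to $\R^{n+1}$ by composing it with the nearest point projection onto $\Q_\ell$, and apply Lemma \ref{L:cr} with $\delta=\sqrt{\Lambda h}$. We get $W=W_0+Zb$, where $W_0$ has Lipschitz constant at most $E^C\e$ and $|b|/h\le E^C\e\Lambda\le\Lambda/12$. Put $U=V+W_0$ and $f=e^{b/h}w$, so that $(hZ+U)f=e^{b/h}(hZ+V+W)w$. Integration by parts gives
\[\|(hZ+U)f\|^2=\|(h\overline Z-\overline U)f\|^2-2h\int\re(\overline ZU)|f|^2\,dxdt\ .\]
A direct computation shows that $-\overline ZV(0,0)=Q(\xi)$. Therefore $-\re\overline ZU\ge1/E-E^C(\ell+\e)\ge1/2E$ in $\Q_\ell$, and
\begin{equation}\label{E:char}
(1+|\xi|^2)\|w\|\le E^Ce^{\Lambda/6}h^{-1/2}\|(hZ+V+W)w\|\ .
\end{equation}

Integrate the squares of \eqref{E:ell} and \eqref{E:char} in $\xi$ and use \eqref{E:T} and \eqref{E:model}. The result is
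\[\|v\|_*\le E^Ce^{\Lambda/6}\big(h^{-1/2}\|Lv\|+h^{1/6}\|v\|_*\big)\ .\]
Since $e^{\Lambda/6}h^{1/6}\le E^{-m_0/6}$, the last term is absorbed when $m_0$ is large.
\end{proof}

We use Lemma \ref{L:car} only through the following maximum principle.

\begin{lemma}\label{L:max}
There is $m=m(n,\lambda)\ge1$ with the following property. Let $\rho,\tau>0$, $h=\tau/\rho^2$, $\Lambda\ge1$ and $\mathcal O=\{|x-x_0|\le\rho h^{1/3},\ |t-t_0|\le\tau h^{1/3}\}$. Assume that \eqref{E:u} holds in $\mathcal O$ and that
\begin{itemize}
\item[(a)] $\psi(x,t)=h\varphi(x_0+\rho x,t_0+\tau t)$ is $E$-pseudoconvex for $A(x_0,t_0)$ in $\Q_\ell$;
\item[(b)] $h+M\tau^{1/2}\le E^{-m}e^{-\Lambda}$;
\item[(c)] $\rho|\nabla A|\le E^{-m}$ and $|A(x,t)-A(x,s)|\le E^{-m}\big(|t-s|/\tau+\sqrt{\Lambda h}\big)$ in $\mathcal O$.
\end{itemize}
Then $(e^\varphi|u|)(x_0,t_0)\le\frac12\max_{\mathcal O}e^\varphi|u|$.
\end{lemma}
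\begin{proof}
In the variables of (a), $h\tau P$ becomes $P_h$, and by (b)
\begin{equation}\label{E:lot}
|P_hu|\le E^{-m}e^{-\Lambda}h^{1/2}(|u|+h|\nabla u|)\quad\text{in }\Q_\ell\ .
\end{equation}
For a suitable $\nu=E^{-C}$, the function $\tilde\psi=\psi-\nu(|x|^2+t^2)$ is $2E$-pseudoconvex. By density, Lemma \ref{L:car} applies to $\tilde\psi$ and $v=\chi e^{\tilde\psi/h}u$, where $\chi\in C_0^\infty(\Q_{\ell/2})$ is a standard cutoff equal to $1$ in $\Q_{\ell/4}$. For large $m$ the terms coming from \eqref{E:lot} are absorbed, and
\[\|e^{\tilde\psi/h}u\|_{L^2(\Q_{\ell/4})}\le h^{-C}e^{-\nu\ell^2/16h}\|e^{\psi/h}(|u|+h|\nabla u|)\|_{L^2(\Q_{\ell/2})}\ .\]
On cylinders of radius $h^2$ and height $h^3$, which are parabolic for $P_h$, both weights vary by a bounded factor. The local maximum estimate and Caccioppoli's inequality on such cylinders give
\[(e^{\psi/h}|u|)(0,0)\le h^{-C}\exp(-E^{-C}h^{-1/3})\max_{\Q_\ell}e^{\psi/h}|u|\ .\]
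As $h\le E^{-m}$, the factor is at most $\frac12$ when $m$ is large.
\end{proof}

The next Lemma is the usual Gaussian bound in the well-posed direction.

\begin{lemma}\label{L:bar}
Let $u$ satisfy \eqref{E:u} and $|u|\le1$ in $B_r\times[-\tau,0]$, with $M^2\tau\le1$. Then
\[|u|\le C\Big(\sup_{B_r}|u(\,\cdot\,,0)|+e^{-cr^2/\tau}\Big)\quad\text{in }B_{r/2\sqrt n}\times[-\tau,0]\ .\]
\end{lemma}
\begin{proof}
By the comparison principle, for every $\beta>0$
\[|u|\le e^{M|t|}\Big(\sup_{B_r}|u(\,\cdot\,,0)|+\sum_{i,\pm}e^{\pm\beta x_i-\beta r/\sqrt n+(\beta^2/\lambda+M\beta)|t|}\Big)\ .\]
Take $\beta=cr/\tau$ with $c$ small.
\end{proof}

We say that a pair $(k,R)$ of positive numbers is \emph{$\e$-admissible} if, for some $\Lambda\ge1$ and all $s>0$,
\begin{equation}\label{E:adm}
\min\Big\{\frac k{M^2},\,kR^2\Big\}\ge\frac{e^{2\Lambda}}{\e^2}\ ,\qquad M\omega(s)\le\e\Big(ks+\Big(\frac{\Lambda s}{R^2}\Big)^{1/3}+\frac1{kR^2}\Big)\ .
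\end{equation}
Sums of a linear term and a cube root appear as moduli in \cite{kt}. The freedom to take $\Lambda\approx\log k$ is what gives the logarithm in \eqref{E:rate}. If $k$ and $R$ are changed by bounded factors, the pair stays admissible with $\e$ changed by a bounded factor.

\begin{lemma}\label{L:ball}
There are $C_0$ and small $\e_1,\theta>0$, depending only on $n$ and $\lambda$, with the following property. Let $(k,R)$ be $\e_1$-admissible, $N=kR^2$ and $k^{-1/2}\le r\le R$. Assume that \eqref{E:om}, \eqref{E:u}, $|u|\le1$ and $R|\nabla A|\le\e_1$ hold in $B_R(y)\times[0,1/k]$. If $|u(\,\cdot\,,0)|\le(r/2R)^{C_0N}$ in $B_r(y)$, then
\[|u|\le e^{-\theta N}\quad\text{in }B_{2\theta R}(y)\times[0,\theta/k]\ .\]
\end{lemma}
\begin{proof}
Let $y=0$. After replacing $R$ by a fixed fraction of it, and $r$ by $\min\{r,R\}$, we may assume that the hypotheses on $A$ and $u$ hold over the closed ball $B$ of radius $4R/\sqrt\lambda$, with $\e=C\e_1$ in place of $\e_1$. As in \cite{av,kt}, we extend $u$ to negative times. Put $A(x,t)=A(x,0)$ for $t<0$ and solve $Pu=0$ there, with the data $u(x,0)$ on $B\times\{0\}$ and on the lateral boundary. The extension is a weak, and hence strong, solution of \eqref{E:u} across $t=0$, and $|u|\le1$.

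Let $j_0=C_1(R/r)^3$ with $C_1\ge2e^4$, and note that $j_0\le C_1N^{3/2}$. Put $a=1/kj_0$, $\s=t+a$, $j=1/k\s$, $\gamma=1/4m$, $A_*=A(0,0)$ and
\[\varphi=N(\log j+j^{-\gamma})-\frac{A_*^{-1}x\cdot x}{8\s}\ .\]
We claim that
\begin{equation}\label{E:claim}
e^\varphi|u|\le e^{2N}\quad\text{in }\K=B\times\{1\le j\le2j_0\}\ .
\end{equation}
In $\K\cap\{t\le0\}$, use Lemma \ref{L:bar} for $|x|<r/2\sqrt n$ and the Gaussian factor elsewhere. Since $r^2/a=C_1NR/r$, we find
\[e^\varphi|u|\le C(2ej_0)^N\big((r/2R)^{C_0N}+e^{-cC_1NR/r}\big)\le e^{2N}\ ,\]
if $C_1$ and then $C_0$ are large. So if \eqref{E:claim} fails, the maximum is attained at a point $(x_0,t_0)$ with $t_0>0$ and $\varphi>2N$. With $j$ and $\s$ evaluated at this point, take
\[\tau=\s\ ,\qquad\rho=Rj^{-1/2}\ ,\qquad h=1/N\ ,\qquad X=x_0/\rho\ .\]
From $\varphi>2N$ we get $j>e$ and $|X|^2\le8\lambda^{-1}\log j$. Hence $\mathcal O\subset\K$, and Lemma \ref{L:max} gives a contradiction once we have checked (a)--(c).

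Up to an additive constant,
\[\psi=-\log(1+t)+j^{-\gamma}(1+t)^\gamma-\frac{A_*^{-1}(X+x)\cdot(X+x)}{8(1+t)}\ .\]
Its derivatives of orders one to three are bounded by $C\log j$. For $A_0=A_*$ one computes $Q+q=\gamma^2j^{-\gamma}$. By \eqref{E:adm} and the inequalities $\Lambda\le N$ and $N^{-1/2}\le Cj^{-1/3}$,
\[|A(x_0,t_0)-A_*|\le\e|x_0|/R+M\omega(\s)\le C\e j^{-1/3}\ .\]
For $A_0=A(x_0,t_0)$, the condition $|q(\xi)|\le1$ forces $|\xi|^2\le C\log j$, and then
\[Q+q\ge\gamma^2j^{-\gamma}-C\e j^{-1/3}\log j\ge\tfrac12\gamma^2j^{-\gamma}\ .\]
So (a) holds with $E=Cj^\gamma$, and $E^m\le Cj^{1/4}$. Next, \eqref{E:adm} gives
\begin{gather*}
h+M\tau^{1/2}\le C\e j^{-1/3}e^{-\Lambda}\ ,\qquad\rho|\nabla A|\le\e j^{-1/2}\ ,\\
M\omega(s)\le\e\Big(\frac s{j\tau}+\Big(\frac{\Lambda hs}{j\tau}\Big)^{1/3}+h\Big)\le C\e j^{-1/3}\Big(\frac s\tau+\sqrt{\Lambda h}\Big)\ .
\end{gather*}
Thus (b) and (c) hold for small $\e$, and \eqref{E:claim} is proved.

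At the time when $j=e^4$, which lies in $[1/2e^4k,1/k]$, \eqref{E:claim} gives $|u|\le e^{-N}$ in $B_{cR}$. Lemma \ref{L:bar}, applied from this time down to $t=0$, finishes the proof.
\end{proof}

The last Lemma carries smallness from $B_r(y)$ to a fixed neighborhood of the origin. Its proof fixes $\epsilon_0$.

\begin{lemma}\label{L:in}
Assume \eqref{E:A}--\eqref{E:u} and $|u|\le Me^{|x|^2H(|x|)}$, with $H\ge1$ nondecreasing, and let $\rho_*>0$. There are $\e,c\in(0,1)$ and $C\ge1$, depending on these data, with the following property. Let $|y|=R\ge C$, let $(k,R)$ be $\e$-admissible, $H(3R)\le\e k$, $0\le t_1\le T-C/k$ and $\frac12\le r\le R/2$. If
\[|u(\,\cdot\,,t_1)|\le(r/R)^{CkR^2}\quad\text{in }B_r(y)\ ,\]
then
\[|u(x,t_1+1/k)|\le\exp\big(-ckR^{2/3}|x|^{4/3}\big)\quad\text{when }\rho_*\le|x|\le R\ ,\ x\cdot y>0\ .\]
\end{lemma}
\begin{proof}
We may take $t_1=0$. When $n=1$, all points below lie on the half-line containing $y$. Let $N=kR^2$, $\s=t+1/k$ and $\rho_0=\rho_*/3$. Choose $R_1\ge2$ with $|x||\nabla A|\le\epsilon_0$ for $|x|\ge R_1/2$. We require $\epsilon_0\le\e_1$.

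\smallskip
\emph{The weight.} Let $\varrho_0=\min\{\rho_0,\epsilon_0/M\}$, $\varrho(s)=\varrho_0+3(s-R_1)_+$ and
\[F(s)=\varrho_0e^{(s-R_1)/\varrho_0}\quad(s\le R_1)\ ,\qquad F(s)=\tfrac{\varrho_0}4\big(3+(\varrho(s)/\varrho_0)^{4/3}\big)\quad(s\ge R_1)\ .\]
Then $F\in C^{2,1}$, $F''=F'/\varrho$ and $F\le\varrho F'\le4F$. For $s\ge\rho_0$ we have $\varrho(s)\le3s$ and $F(s)\approx s^{4/3}$, and $\varrho/F'^3$ is bounded. Put $\vartheta=\theta^2/8$, $\beta=\vartheta R^2/F(2R)\approx R^{2/3}$ and
\[\varphi=\frac{\beta F(|x|)}\s+K(\s)\ ,\qquad K(\s)=-\vartheta\gamma R^2\,\frac{(k\s-2)^2}\s\ .\]
Here $\gamma>0$ is independent of $R$ and so small that
\begin{equation}\label{E:gam}
8\vartheta\gamma R^2\varrho\le\lambda^2\beta^3F'^3\quad\text{on }[\rho_0,\infty)\ .
\end{equation}
Let $T_1=4+2\sqrt{2/\gamma}$ and $\K=\{\rho_0\le|x|\le2R,\ 1\le k\s\le T_1\}$. Fix $\eta\in(0,1)$ with $F(\eta R)<\gamma F(2R)/8$ for all large $R$.

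\smallskip
\emph{Bounds for $u$.} Let $S=Me^{9R^2H(3R)}$, so that $S\le e^{10\e N}$ for large $R$. Lemma \ref{L:ball} applies to $u/S$ in the balls $B_{|z|/2}(z)$, $\eta R\le|z|\le2R$, with any parameter $k'$ comparable to $k$, if $\e$ is small and $C$ is large. Each such $z$ is joined to $y$ by a chain $z_i$ in the same annulus, of length bounded independently of $R$, with $B_{\theta|z_{i+1}|/2}(z_{i+1})\subset B_{\theta|z_i|}(z_i)$. Apply the Lemma at $y$ with the given $r$, and then along the chain with the radii $\theta|z_i|/2$. Each step divides the exponent of smallness by a constant. Thus, given $B\ge1$, we can take $C$ large and $\e$ small so that a last application at $z$ gives
\[|u(z,t)|\le Se^{-\theta k'|z|^2/4}\quad\text{for }k/B\le k'\le Bk\ ,\ 0\le t\le\theta/k'\ .\]
Take $B=\max\{T_1/\theta,\,8/\theta\eta^2\}$. The choices $k'=\theta/\s$ and $k'=Bk$ show that in $\K$
\[|u|\le e^{-\vartheta R^2/\s}\ \text{ if }|x|\ge R\ ,\qquad|u|\le e^{-N}\ \text{ if }|x|\ge\eta R\text{ and }t\le\theta/Bk\ .\]
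Since $\varphi\le\vartheta R^2/\s\le N$, we have $e^\varphi|u|\le1$ in both regions. Also, $H(3R)\le\e k$ implies $|u|\le e^{\beta F(|x|)/\s}$ in $\K$, for small $\e$ and large $R$.

\smallskip
\emph{The maximum.} Suppose that $\max_\K e^\varphi|u|>1$ and that it is attained at $(x_0,t_0)$. From now on $\s$, $\varrho$, $F$ and $F'$ are evaluated there. The last bound for $u$ gives
\begin{equation}\label{E:loc}
|K(\s)|\le2\beta F/\s\ ,\quad\text{that is,}\quad\gamma(k\s-2)^2\le2F/F(2R)\ .
\end{equation}
Hence $k\s\le T_1/2$, and $k\s\le3/2$ is possible only if $|x_0|>\eta R$. It follows that $|x_0|<R$ and $t_0>\theta/Bk$. We claim that $|x_0|<2\rho_0$. If not, apply Lemma \ref{L:max} with
\[\rho=\varrho\ ,\qquad h=\frac\s{\beta\varrho F'}\ ,\qquad\tau=a\s\ ,\qquad a=\frac\varrho{\beta F'}\ .\]
As $\varrho/F'$ increases on $[R_1,2R]$ and is bounded on $[\rho_0,R_1]$, we have $a\le36/\vartheta$ for large $R$. Moreover $1/N\le h\le C'/k$ and $\tau\le C'/k$, with $C'$ independent of $\e$, $k$ and $R$. So $\mathcal O\subset\K$ for small $\e$. Now
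\[\psi=\frac{f(x)}{1+at}+g(t)\ ,\qquad f(x)=\frac{F(|x_0+\varrho x|)}{\varrho F'}\ ,\qquad g(t)=hK(\s(1+at))\ .\]
The function $f$ and its derivatives up to order three are bounded by a constant depending on $n$. With $e=x_0/|x_0|$ we have $\nabla f(0)=e$ and $D^2f(0)\ge e\otimes e$. Since $K''=-8\vartheta\gamma R^2/\s^3$, we have $g''(t)=g''(0)(1+at)^{-3}$, and $|g''(0)|\le\lambda^2$ by \eqref{E:gam}. By \eqref{E:loc}, $|g(0)|\le2$. The inequality $|K'|\le|K|/\s+\sqrt{2|KK''|}$ then gives $|g'(0)|\le2a+2$. Finally, for every $\xi$,
\[Q(\xi)\ge g''(0)+2a^2f(0)+4aA_0e\cdot e+4(A_0e\cdot e)^2\ge3\lambda^2\ .\]
Thus (a) holds with $E=E(n,\lambda)$. In $\mathcal O$ we have $\varrho|\nabla A|\le6\epsilon_0$, and we fix $\epsilon_0=\min\{\e_1,E^{-m}/6\}$. By \eqref{E:adm},
\[h+M\tau^{1/2}\le C'\e e^{-\Lambda}\ ,\qquad M\omega(s)\le2\e\big(ks+\sqrt{\Lambda/N}\big)\le C'\e\big(s/\tau+\sqrt{\Lambda h}\big)\ .\]
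So (b) and (c) hold for small $\e$, and Lemma \ref{L:max} contradicts maximality. This proves the claim.

By the claim and \eqref{E:loc}, $k\s=2+O(R^{-2/3})$ at $(x_0,t_0)$. So, whether or not the maximum exceeds $1$,
\[\max_\K e^\varphi|u|\le\exp\big((\tfrac12+o(1))\beta kF(2\rho_0)\big)\quad\text{as }R\to\infty\ .\]
Since $\varphi(x,1/k)=\frac12\beta kF(|x|)$, the Lemma follows for $|x|\ge3\rho_0$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{T:1}]
As $\alpha>1/3$, there are $\gamma_0,s_0>0$ such that
\begin{equation}\label{E:mono}
\omega(s)^3/s^{1+\gamma_0}\quad\text{is increasing on }(0,s_0]\ .
\end{equation}
Together with concavity, this shows that $\log(1/\delta(R))\approx\log R$, that $k_0(R)=\Omega(R)/R^2$ is nondecreasing, and that $k_0(2R)\le Ck_0(R)$.

We first check that, given $\e\in(0,1)$, the pair $(Kk_0(R),R)$ is $\e$-admissible for all large $K$ and $R$. Take
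\[\Lambda=\min\big\{\log R,\ \max\{1,\tfrac12\log k_0(R)\}\big\}\ .\]
The first condition in \eqref{E:adm} holds for large $K$. Define $\delta'\le\delta$ by $M^3\omega(\delta')^3/\delta'=\e^3\Lambda/R^2$. By \eqref{E:mono}, $M\omega(s)\le\e(\Lambda s/R^2)^{1/3}$ for $s\le\delta'$. For $s\ge\delta'$ we have $\omega(s)\le s\omega(\delta')/\delta'$, so it suffices to show that $\omega(\delta')/\delta'\le Ck_0(R)$.

Let $\iota(s)=1-s\omega'(s)/\omega(s)\in[0,1]$. We claim that $\iota\le C\Lambda/\log R$ on $(0,\delta]$. If $\alpha<1$, this holds because $\Lambda\ge c\log R$. If $\alpha=1$, then $\iota$ is nondecreasing on $(0,s_0]$, after decreasing $s_0$, and
\[\iota(\delta)\log\frac{s_0}\delta\le\int_\delta^{s_0}\iota(s)\,\frac{ds}s\le\log k_0(R)+C\le C\Lambda\ .\]
From the claim and \eqref{E:mono},
\[\log\frac{\omega(\delta')/\delta'}{k_0(R)}=\int_{\delta'}^\delta\iota(s)\,\frac{ds}s\le\frac{C\Lambda}{\log R}\log\frac{M^3\log R}{\e^3\Lambda}\ ,\]
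which is bounded independently of $R$. This proves admissibility.

The hypotheses are invariant under translations in $x$, up to a change of $M$. So we may assume that $|u|\ge c_*>0$ in $\overline B_{\rho_*}\times[0,\rho_*]$ for some $\rho_*\in(0,T)$. Apply Lemma \ref{L:in} with $H=Ck_0$, $t_1=0$ and $k=Kk_0(R)$, where $K$ is large and fixed. For large $R=|y|$ its conclusion is false at $|x|=\rho_*$. Hence
\[\sup_{B_{r/2}(y)}|u(\,\cdot\,,0)|\ge(r/2R)^{CK\Omega(R)}\quad\text{for }1\le r\le R\ .\]
By the interior estimates, a H\"older norm of $u(\,\cdot\,,0)$ on $B_{2R}$ is at most $e^{C\Omega(R)}$. This turns the last inequality into the stated bound in $L^2(B_r(y))$.
\end{proof}

\section{Proof of Theorem \ref{T:2}}\label{S:3}
Let $n\ge2$. For the next Lemma, assume that $\omega(s)^3/s$ is nondecreasing on $(0,s_0]$ and that $\omega(s)/s\to\infty$ as $s\to0$. Given a large $b$, choose $s_0\ge\delta_1>\delta_2>\dots$ so that
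\[\omega(\delta_1)\le1/b\ ,\qquad\kappa_{j+1}=b^2\kappa_j\ ,\qquad\text{where }\kappa_j=\omega(\delta_j)/\delta_j\ .\]
Since $\omega(\delta_j)^2\kappa_j$ does not increase with $j$, we have $\omega(\delta_{j+1})\le\omega(\delta_j)/b$. Put $\Theta(\xi)=(\xi_1+i\xi_2)^2$ and define the symmetric matrix $A(t)$ by
\begin{equation}\label{E:coef}
A(t)\xi\cdot\xi=|\xi|^2+\sum_{j\ge1}\re\big(i\kappa_j\delta_je^{it/\delta_j}\Theta(\xi)\big)\ ,\qquad\xi\in\Rn\ .
\end{equation}
Then $|A-I|\le2/b$ and $|A(t+s)-A(t)|\le\sum\kappa_j\min\{s,2\delta_j\}\le6\omega(s)$.

\begin{lemma}\label{L:ex}
There are $b,L,\epsilon>0$, depending only on $n$, with the following property. Let $0\le\phi\in C^2(\Rn)$. Assume that for every large $x$ we have $|\nabla\phi(x)|\ge|x|$, and there is $j$ with
\begin{equation}\label{E:phi}
|D^2\phi(x)|\le\epsilon\kappa_j\ ,\qquad\kappa_j\delta_j^2|\nabla\phi(x)|^2\ge4L\log|\nabla\phi(x)|\ .
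\end{equation}
Then, for the coefficients \eqref{E:coef}, there is a real $u$ with $u(\,\cdot\,,0)\not\equiv0$ and
\[|Pu|\le|u|+|\nabla u|\ ,\qquad|u|\le Ce^{-\phi/2}\qquad\text{in }\Rn\times[0,1]\ .\]
\end{lemma}
\begin{proof}
We choose $b$ and $\epsilon$ first, then $L$, and last a large number $\mu$. Set
\[\tau(x)=(|\nabla\phi(x)|^2+\mu)^{1/2}\ ,\qquad\mathcal E(x,t)=e^{\mu t-\phi(x)}\ .\]
Exponents $C$ of $\tau$ depend only on $n$. Constant factors are absorbed into powers of $\tau\ge\sqrt\mu$.

For large $\tau$, let $j(\tau)$ be the largest $j$ with $\kappa_j\delta_j^2\tau^2\ge L\log\tau$. It is nondecreasing and tends to infinity. By \eqref{E:phi}, if $\mu$ is large,
\begin{equation}\label{E:hess}
|\nabla\tau(x)|\le|D^2\phi(x)|\le\epsilon\kappa_{j(\tau(x)/2)}\quad\text{for all }x\in\Rn\ .
\end{equation}

\smallskip
\emph{Step 1. Wave packets.} Fix $z_0=(x_0,t_0)$ and write
\begin{gather*}
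\tau=\tau(x_0)\ ,\quad j=j(\tau)\ ,\quad\delta=\delta_j\ ,\quad\kappa=\epsilon\kappa_j\ ,\quad\Lambda=\kappa_j\delta^2\tau^2\ge L\log\tau\ ,\\
\ell=(24/\epsilon)^{1/2}\tau\delta\ ,\quad y=x-x_0\ ,\quad s=(t-t_0)/\delta\ ,\quad\mathcal D=\{|y|\le3\ell,\ |s|\le8\}\ .
\end{gather*}
We have $\kappa\le1/\delta\le\tau^2$ and $1/\tau\le\ell\le\tau$. As $\tau\to\infty$, $\kappa\delta\to0$, so $\ell=o(\tau/\kappa)$ and $\Lambda=o(\tau^2/\kappa)$. By \eqref{E:hess} and continuity, $|D^2\phi|\le\kappa$ and $|\tau(x)-\tau|\le\tau/2$ when $|y|\le\tau/2\kappa$, and in particular in $\mathcal D$. Since $\phi\ge0$, Taylor's formula at $y=-\nabla\phi(x_0)/2\kappa$ gives $\phi(x_0)\ge3|\nabla\phi(x_0)|^2/8\kappa$. Therefore
\begin{equation}\label{E:small}
\Lambda=o\big(\min_{\mathcal D}\phi\big)\quad\text{as }x_0\to\infty\ .
\end{equation}

Let $S=\int_{t_0}^tA$ and $J=(I-4\kappa S)^{-1}$. For each $\zeta\in\mathbb C^n$, the function
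\[g=\mathcal E(z_0)(\det J)^{1/2}\exp\big(\zeta\cdot y-S\zeta\cdot\zeta-\kappa J(y-2S\zeta)\cdot(y-2S\zeta)\big)\]
solves $Pg=0$ in $\mathcal D$. So do the components of $\nabla_\zeta g=J(y-2S\zeta)g$.

We take $\zeta=\eta+i\xi$, with $\eta=-\nabla\phi(x_0)$ and $\xi=\nu\tau e$. The unit vector $e$ lies in the $(\xi_1,\xi_2)$-plane and satisfies $e^{it_0/\delta}\Theta(e)=\pm i$. As $|\Theta(\eta/\tau)|\le1$, the sign can be chosen so that
\[w=e^{it_0/\delta}\big(\Theta(e)-\Theta(\eta/\tau)\big)\quad\text{satisfies}\quad|\re w|\le1\le|\im w|\ ,\quad|w|\le2\ .\]
The number $\nu=1+O(1/b)$ is fixed by $A^-(t_0)\xi\cdot\xi=A^-(t_0)\eta\cdot\eta+\mu$, where $A^-$ is \eqref{E:coef} with only the terms of index less than $j$. In $\mathcal D$ we then have
\[S\xi\cdot\xi-S\eta\cdot\eta-\mu(t-t_0)=\Lambda\big(\re[(e^{is}-1)w]+O(1/b)\big)\ .\]
Indeed, $A^-$ and $\mu$ together contribute $O(\tau^2\delta^2\sum_{l<j}\kappa_l)$, and the indices above $j$ contribute $O(\tau^2\sum_{l>j}\kappa_l\delta_l^2)$. Moreover,
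\[|\phi(x)-\phi(x_0)+\eta\cdot y|\le\tfrac12\kappa|y|^2\ ,\qquad\re\kappa J(y-2S\zeta)\cdot(y-2S\zeta)\ge\tfrac34\kappa|y|^2-C\epsilon\Lambda\ .\]
Hence, for $b$ large and $\epsilon$ small,
\begin{equation}\label{E:prof}
\log(|g|/\mathcal E)\le\Lambda\big(\re[(e^{is}-1)w]+\tfrac1{20}\big)-\tfrac14\kappa|y|^2\le5\Lambda\quad\text{in }\mathcal D\ .
\end{equation}

There are $-2\pi<s_-<0<s_+<2\pi$ with $e^{is_\pm}w=-|w|$. As $|w|+\re w\ge\sqrt2-1$, we have $\re[(e^{is}-1)w]\le-\frac3{10}$ when $|s-s_\pm|\le\frac1{20}$. Call $\{|y|<\ell,\ s_-<s<s_+\}$ the \emph{core} of the packet. Let $\chi$ be a smooth cutoff, equal to $1$ on the core and supported in $\{|y|\le2\ell,\ s_--\frac1{20}\le s\le s_++\frac1{20}\}$, with derivatives up to order two bounded by $\tau^C$. Since $\kappa\ell^2=24\Lambda$, \eqref{E:prof} gives
\begin{equation}\label{E:cut}
g(z_0)=\mathcal E(z_0)\ ,\qquad|g|\le\tau^{-L/4}\mathcal E\quad\text{on $\operatorname{supp}\chi$ outside the core.}
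\end{equation}
In $\mathcal D$, the first derivatives in $(x,t)$ of $\log g$ and $\log\mathcal E$ are $O(\tau^2)$.

\smallskip
\emph{Step 2. A random superposition.} Tile $\Rn\times[0,1]$ by the maximal dyadic cubes $\Q$ with side at most $\min_\Q\tau^{-3}$. As $|\nabla\tau|\le\tau^2$, the side of $\Q$ is comparable to $\tau_\Q^{-3}$, where $\tau_\Q$ is the value at the center $z_\Q$. Let $g_\Q$, $\chi_\Q$ be the packet and cutoff at $z_\Q$, and set
\[U=\re\sum_\Q\chi_\Q\big(c_\Q g_\Q+c_\Q'\cdot\nabla_\zeta g_\Q\big)\ .\]
The vectors $(c_\Q,c'_\Q)$ are independent and uniformly distributed in the unit ball of $\mathbb C^{n+1}$.

Fix $\Q$ and let $\tau=\tau_\Q$. If $\operatorname{supp}\chi_{\Q'}$ meets $\Q$, then $\tau_{\Q'}\approx\tau$ and $\Q\subset\mathcal D_{\Q'}$. There are at most $\tau^C$ such $\Q'$. On $\Q$, each of these $|g_{\Q'}|$, and also $\mathcal E$, varies by a factor of at most $2$. Let $m_\Q$ be the largest value taken on $\Q$ by any of these $|g_{\Q'}|$, so that $m_\Q\ge\mathcal E(z_\Q)$. On $\Q$, the functions $U$, $\nabla U$ and their first derivatives in $(x,t)$ are bounded by $\tau^Cm_\Q$. By \eqref{E:cut},
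\begin{equation}\label{E:PU}
|PU|\le\tau^{C-L/4}m_\Q\quad\text{in }\Q\ .
\end{equation}

Let $\Q'$ realize $m_\Q$. Then $|g_{\Q'}|\ge m_\Q/2\ge\mathcal E/4$ on $\Q$, so $\Q$ lies in the core of this packet by \eqref{E:cut}. Fix $z\in\Q$. Consider the linear map that takes $(c,c')$ to the value and gradient at $z$ of $(c+c'\cdot J(y-2S\zeta))g_{\Q'}$. It is invertible on $\mathbb C^{n+1}$, and its inverse has norm at most $\tau^C/m_\Q$. Conditioning on the other coefficients, we obtain
\[\mathbb P\big(|U(z)|+|\nabla U(z)|\le\s m_\Q\big)\le\tau^C\s^{n+1}\quad\text{for all }\s>0\ .\]

Let $\s=\tau^{-C_2}$, with $C_2\ge4$, and let $\Gamma_\Q$ be the set of points of $\Q$ within distance $\s$ of $\partial\Q$. It has a $\s$-net with at most $C\s^{-n}$ points. If $|U|+|\nabla U|\le\s m_\Q$ somewhere in $\Gamma_\Q$, then $|U|+|\nabla U|\le\tau^C\s m_\Q$ at a point of the net. So this event has probability at most $\tau^{C-C_2}$, with $C$ independent of $C_2$. Since $\tau(x)\ge|x|$ for large $x$, we can fix $C_2=C_2(n)$ so that, for large $\mu$,
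\[\sum_\Q\tau_\Q^{C-C_2}\le\int_{\Rn}\tau(x)^{-n-1}\,dx<1\ .\]
Hence there is a choice of coefficients for which
\begin{equation}\label{E:low}
|U|+|\nabla U|>\s m_\Q\quad\text{in }\Gamma_\Q\ ,\ \text{for every }\Q\ .
\end{equation}

\smallskip
\emph{Step 3. Moving the error into the sets $\Gamma_\Q$.} Let $\theta_\Q$ be smooth, supported in the interior of $\Q$ and equal to $1$ on $\Q\setminus\Gamma_\Q$, with derivatives of order $l\le2$ bounded by $C\s^{-l}$. Let $v_\Q$ be the solution of $Pv_\Q=-\theta_\Q PU$ in $\Rn\times[0,1]$, $v_\Q(\,\cdot\,,1)=0$, given by Duhamel's formula. The kernel is Gaussian, so $|v_\Q|+|\nabla v_\Q|\le C\sup_\Q|PU|$. Set $u=U+\sum\theta_\Q v_\Q$. In $\Q$,
\[Pu=(1-\theta_\Q^2)PU+[P,\theta_\Q]v_\Q\ ,\]
which vanishes outside $\Gamma_\Q$. By \eqref{E:PU}, if $L=L(n)$ is large,
\[|Pu|+|u-U|+|\nabla(u-U)|\le\s^{-2}\tau^{C-L/4}m_\Q\le\tfrac12\s m_\Q\quad\text{in }\Q\ .\]
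With \eqref{E:low}, this gives $|Pu|\le|u|+|\nabla u|$ everywhere. It also gives $|u|+|\nabla u|>0$ on the sets $\Gamma_\Q$, which cover $\{t=0\}$. Finally, $|u|\le\tau^Cm_\Q$ in $\Q$. By \eqref{E:prof} and \eqref{E:small}, this is at most $e^{-(1-o(1))\phi}$ as $x\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
If $\omega(s)/s$ is bounded, take $A=I$ and $u=(2-t)^{-n/2}e^{-|x|^2/4(2-t)}$. Otherwise, take $s_0$ as in \eqref{E:mono} and let $\phi$ be the radial function with
\[\phi(0)=\phi'(0)=0\ ,\qquad\phi''(R)=ck_0(R)\ ,\qquad k_0(R)=\Omega(R)/R^2\ .\]
As $k_0$ is nondecreasing and doubling, at $|x|=R$ we have $|D^2\phi|=ck_0$, $|\nabla\phi|\approx cRk_0$ and $\phi\approx c\Omega$, with constants independent of $c$. Also $k_0\to\infty$ and $\log|\nabla\phi|\le C\log R$.

Let $c<\epsilon/b^2$. For large $R$ choose $j$ with $ck_0\le\epsilon\kappa_j<b^2ck_0$. Then $\kappa_j<k_0$, so $\delta_j>\delta(R)$ and $\delta_j/\delta(R)\ge k_0/\kappa_j\ge\epsilon/b^2c$. By \eqref{E:rate} and \eqref{E:mono},
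\[\kappa_j\delta_j^2|\nabla\phi|^2=\frac{\omega(\delta_j)^3}{\delta_j}\,\frac{|\nabla\phi|^2}{\kappa_j^2}\ge\Big(\frac\epsilon{b^2c}\Big)^{\gamma_0}\frac{\epsilon^2}{Cb^4}\,\log R\ .\]
Thus \eqref{E:phi} holds when $c$ is small, and Lemma \ref{L:ex} gives the required solution.
\end{proof}

\section{Proof of Theorem \ref{T:3}}\label{S:4}
Each application of Lemma \ref{L:in} advances time by $1/k$. Condition \eqref{E:osg} ensures that these steps have an infinite sum.

\begin{proof}[Proof of Theorem \ref{T:3}]
Suppose that $u(x^*,t^*)\ne0$ with $0<t^*<T$. A translation replaces $H(r)$ by $4H(2r)$ and changes $M$, $N$ and $\epsilon$, so we may assume that $x^*=0$. Choose $\rho_*>0$ with $t^*+2\rho_*\le T$ and
\begin{equation}\label{E:nz}
|u|\ge c_*>0\quad\text{in }\overline B_{\rho_*}\times[t^*,t^*+\rho_*]\ .
\end{equation}
Let $\e,c,C$ be the constants of Lemma \ref{L:in}. Fix a unit vector $y_0$, a number $L\ge2$ with $cL^{2/3}\ge3C$, and $K\ge\max\{C/\rho_*,\,9M^2/\e^2\}$. Put
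\[R_j=L^j\ ,\qquad G_j=H(R_j^4)+R_j^4\omega(R_j^{-4})\ ,\qquad k_j=KG_j\ .\]
The sequence $G_j$ is nondecreasing, and $\sum1/G_j=\infty$ by \eqref{E:osg}. Call $j$ \emph{good} if $G_j\le j^2$. The sum of $1/k_j$ over the good indices still diverges.

By concavity, $\omega(s)\le G_j(s+R_j^{-4})$ for all $s$. So for large good $j$, the pair $(k_j,R_j)$ is $\e$-admissible with $\Lambda=1$, and $H(3R_j)\le\e k_j$. Consider the statement
\[(S_{j,t})\qquad|u(\,\cdot\,,t)|\le e^{-Ck_jR_j^2}\quad\text{in }B_{R_j/2}(R_jy_0)\ .\]
By the decay hypothesis, $(S_{j,0})$ holds for all large good $j$. If $j$ is large and good, $t\le t^*+\rho_*$ and $(S_{j,t})$ holds, then Lemma \ref{L:in} gives
\begin{equation}\label{E:step}
|u(x,t+1/k_j)|\le\exp\big(-ck_jR_j^{2/3}|x|^{4/3}\big)\quad\text{for }\rho_*\le|x|\le R_j\ ,\ x\cdot y_0>0\ .
\end{equation}
By the choice of $L$, this implies $(S_{i,t+1/k_j})$ for every $i<j$ with $R_i\ge2\rho_*$.

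Since $1/k_j\le\rho_*$, there are good indices $j_1<\dots<j_l$, with $j_1$ arbitrarily large, such that $\bar t=\sum_i1/k_{j_i}$ lies in $[t^*,t^*+\rho_*]$. Start from $(S_{j_l,0})$ and apply \eqref{E:step} with $j=j_l,\dots,j_1$ in turn. We obtain
\[|u(\rho_*y_0,\bar t)|\le\exp\big(-cR_{j_1}^{2/3}\rho_*^{4/3}\big)\ ,\]
which contradicts \eqref{E:nz} for large $j_1$.
\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{T:1}]
The first part gives $u(\,\cdot\,,0)\equiv0$. Let $H(r)=1+M\Omega(r)/r^2$. For some $a\ge1$ and all large $r$ we have $\delta(r)\ge r^{-a}$, and so $H(r)+r\omega(1/r)\le Cr^a\omega(r^{-a})$. The substitution $s=r^{-a}$ shows that Osgood's condition implies \eqref{E:osg}, and Theorem \ref{T:3} applies.
\end{proof}

\section{Proof of Theorem \ref{T:4}}\label{S:5}
At this scale of decay, a direct iteration of Lemma \ref{L:ball} suffices.

\begin{proof}[Proof of Theorem \ref{T:4}]
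For the first part we may assume that $u(0,0)\ne0$. Let $R=|y|$ be large and
\[\varrho(z)=\min\{R^{1/3},\ c_0(1+|z|)\}\ .\]
By \eqref{E:A}, we can fix $c_0>0$ so that $\varrho(z)|\nabla A|\le\e_1$ in $B_{\varrho(z)}(z)$. Taking $\Lambda=(M/\e_1)^3R^{2/3}$ in \eqref{E:adm}, we see that $(k,\varrho(z))$ is $\e_1$-admissible for all $k\ge e^{CR^{2/3}}$. Also, $|u|\le S=\exp(e^{CR^{2/3}})$ in $B_{2R}\times[0,T]$. On the segment from $y$ to $0$ there is a chain $y=z_0,\dots,z_l=0$ with $l\le CR^{2/3}$ and
\[B_{\theta\varrho(z_{i+1})}(z_{i+1})\subset B_{2\theta\varrho(z_i)}(z_i)\ .\]

Suppose that $|u(\,\cdot\,,0)|\le\exp(-e^{NR^{2/3}})$ in $B_{1/2}(y)$. Apply Lemma \ref{L:ball} to $u/S$ in the balls $B_{\varrho(z_i)}(z_i)$ in turn. The first step divides the exponent of smallness by at most $C\log R$, and each later step divides it by a constant. If $N$ is large, all the values of $k$ used exceed $e^{NR^{2/3}/2}$, so every step is allowed. We get $|u(0,0)|\le S\exp(-e^{NR^{2/3}/2})$, which is false for large $N$ and $R$. The resulting lower bound for the supremum gives the bound in $L^2(B_1(y))$, as in Theorem \ref{T:1}.

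For the second part, note that $\kappa_j^3\delta_j^2=1$ when $\omega(s)=s^{1/3}$. So \eqref{E:phi} asks for an index $j$ with
\[\epsilon^{-1}|D^2\phi|\le\kappa_j\le|\nabla\phi|\,(4L\log|\nabla\phi|)^{-1/2}\ .\]
Take $\phi=\exp(c(1+|x|^2)^{1/3})$. As $x\to\infty$, both ends of this interval tend to infinity, and $|D^2\phi|(\log|\nabla\phi|)^{1/2}/|\nabla\phi|\to\frac23c^{3/2}$. For small $c$ the ratio of the ends exceeds $b^2$, so such a $j$ exists, and Lemma \ref{L:ex} applies.
\end{proof}

\end{document}
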